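\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\va}{\boldsymbol{a}}
\newcommand{\vb}{\boldsymbol{b}}
\newcommand{\vc}{\boldsymbol{c}}
\newcommand{\vd}{\boldsymbol{d}}
\newcommand{\vf}{\boldsymbol{f}}
\newcommand{\vg}{\boldsymbol{g}}
\newcommand{\vs}{\boldsymbol{s}}
\newcommand{\vt}{\boldsymbol{t}}
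\newcommand{\vu}{\boldsymbol{u}}
\newcommand{\vy}{\boldsymbol{y}}
\newcommand{\vpi}{\boldsymbol{\pi}}
\newcommand{\sbar}{\overline{s}}
\newcommand{\wbar}{\overline{w}}
\newcommand{\fbar}{\overline{f}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\dist}{\mathrm{dist}}

\title{Simpler Mincost Flow via a Stack of Static Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of van den Brand, Gao, Jambulapati, Lee, Liu, Peng and Sidford that an exact mincost flow on $m$ edges, with integer capacities and costs bounded by $U$, can be found in time $\Ot(m^{3/2-1/58}\log^2 U)$. It is built from three pieces:
\begin{enumerate}
\item A greedy descent on vertex potentials, in which a step shifts one side of a cut and rereads one random edge.
\item A data structure for finding these cuts. It is a stack of static trees, and its graph changes only by inserting a batch of edges or undoing the last insertion.
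\item A retry rule, analyzed by one linear recurrence, under which outdated edge weights can simply be left in the data structure.
\end{enumerate}
A stack of height three gives time $\Ot(m^{4/3}\log^2 U)$, and any constant height $L$ gives $\Ot(m^{1+1/L}\log^2 U)$. Faster algorithms are known, and the contribution is the proof. Beyond textbook facts, it uses only the construction of a congestion approximator for a static undirected graph.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the minimum cost flow (mincost flow) problem we are given a directed graph with edge capacities and costs, and must meet prescribed vertex demands as cheaply as possible. Maximum flow, bipartite matching and shortest paths with negative lengths are special cases.

On sparse graphs with large capacities, the exponent $3/2$ of Daitch and Spielman \cite{DS08} stood for over a decade. It was improved by maintaining electrical flows dynamically, first for maxflow \cite{GLP21} and then for mincost flow \cite{AMV21,BGJ22}. The main theorem of \cite{BGJ22} is the bound $\Ot(m^{3/2-1/58}\log^2 U)$. Its proof combines dynamic Schur complements, heavy hitter sketches, a mechanism from differential privacy and a robust interior point method (IPM). Later algorithms run in almost-linear time \cite{CKL22,BCK24,KMPS26} and, very recently, in near-linear time \cite{Wic26}. They rely either on fully dynamic graph hierarchies or on accelerated stochastic optimization.

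We show that plain greedy descent and a static tree construction are enough.

\begin{theorem}
\label{thm:main}
Fix an integer $L\ge 2$. Let $G=(V,E)$ be a directed graph with $m$ edges, integer capacities in $[1,U]$ and integer costs in $[-U,U]$, and let $\vd\in\Z^V$ be a feasible demand. A randomized algorithm finds, with high probability, an exact minimum cost flow routing $\vd$ in time $\Ot(m^{1+1/L}\log^2 U)$. In particular, for $L=3$ the time is $\Ot(m^{4/3}\log^2U)\le\Ot(m^{3/2-1/58}\log^2 U)$.
\end{theorem}

The one result we import is Theorem~\ref{thm:rst}, which has been available since 2014 \cite{RST14,Pen16}. It approximates the cuts of a single fixed undirected graph within a polylogarithmic factor, and involves no directions, costs, updates or exact solutions. Everything else is proved here, including the handling of large $U$ and the recovery of an exact flow.

\subsection{Key Algorithmic Pieces}

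\paragraph{Descent along cuts.} We minimize a smoothed dual objective over vertex potentials. The potentials give each edge a flow and a weight. If the flow has a large imbalance across some cut, relative to the weight of that cut, then shifting one side lowers the objective by an inverse polylogarithmic amount. Only $\Ot(m)$ such steps are possible.

\paragraph{A stack of static trees.} The cuts come from a tree that approximates the weighted graph. To insert a batch of edges, we rebuild the part of the tree above their endpoints. To undo the insertion, we put the old part back.

\paragraph{Retrying in place of deleting.} When the weight of an edge changes, we insert a copy with the new weight and keep the old copy. If the search for a cut fails, we replace the top batch by up-to-date weights and try again. After $O(\log m)$ failures in a row we do the same one level lower. We prove that running out of levels certifies near-optimality.

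\subsection{Related Work}

\paragraph{Descent along cycles and cuts.} Chen et al.\ \cite{CKL22} introduced the $\ell_1$ IPM, which improves a flow along one cycle at a time. They analyzed their data structure against a fixed optimal solution, through a rebuilding game. Our retry rule descends from that game. Van den Brand et al.\ \cite{BCK24} moved the method to the dual, where cycles become cuts, and our descent is a variant of theirs. They find cuts with a fully dynamic tree cut sparsifier, built from decremental expander decompositions. Li and Wice \cite{LW26} remove the outer IPM for maxflow but keep a dynamic cut search. Kyng et al.\ \cite{KMPS26} simplify the primal method by extracting cycles from a fully dynamic distance oracle. We need none of these dynamic structures.

\paragraph{Static congestion approximators.} The closest work is by Wice \cite{Wic26}, who obtains near-linear time from the same static tool that we use. Several ideas below also appear there, and we claim no priority for them: using the cuts of a static approximator as directions for a dual barrier, doubling the scale of the objective between phases, and refreshing stored edge data by sampling an edge that crosses the current cut. Wice keeps one family of cuts for a whole phase. To make that converge he adds an exponentially growing penalty, and applies linear coupling of gradient and mirror steps to an augmented objective, with variance-reduced gradient estimates whose accumulated variance must be bounded. We spend a factor $m^{1/L}$ on rebuilding trees instead. In exchange there is one iterate, every step decreases the objective, and convergence comes down to Lemmas~\ref{lem:progress} and~\ref{lem:fail}.

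\paragraph{Incremental sparsifiers and scaling.} Restricting a tree sparsifier to the endpoints of new edges, and recursing, is the method of Chen et al.\ \cite{CGH20} for incremental approximate maxflow. Section~\ref{sec:stack} adds undoing and sampling to it. Section~\ref{sec:final} uses capacity scaling \cite{Gab85}, cost scaling \cite{GT90} and isolation by random perturbation \cite{KS01,DS08}; a similar reduction appears in \cite{CKL22}. What we believe is new is that insertions and undoing suffice for the greedy descent.

\subsection{General Notation}

Vectors are bold, and their entries are not. For a vertex set $S$, we write $\one_S$ for its indicator, $\vg(S)=\sum_{v\in S}g_v$, and $\partial S$ for the edges with exactly one endpoint in $S$. The integer $L$ is a constant and $k=\lceil m^{1/L}\rceil$. The notation $\Ot(\cdot)$ hides powers of $\log m$, which may depend on $L$. ``With high probability'' (whp.) means with probability $1-m^{-C}$ for any constant $C$ chosen in advance. We assume $U\ge2$ and that $m$ exceeds a suitable constant. Running times count arithmetic operations.

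\subsection{Organization}

Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelim} states the facts we import. Section~\ref{sec:stack} builds the data structure. Section~\ref{sec:descent} gives the descent and its analysis. Section~\ref{sec:final} deduces Theorem~\ref{thm:main}.

\section{Overview}
\label{sec:overview}

\subsection{Overview of the Descent}

The dual of mincost flow asks for potentials $\vy$ minimizing a function $D(\vy)=\sum_e a_e|s_e|-\vb^\top\vy$, where $s_e$ is the potential difference across $e$ minus its cost. After smoothing the absolute values, the gradient of edge $e$ is stable as long as $s_e$ moves by much less than $1/w_e$, where $w_e=1/(a_e^{-1}+|s_e|)$. So if a cut has total weight at most $\gamma$, we may shift one side by slightly less than $1/\gamma$. A step then rereads one edge of the cut, chosen in proportion to its weight. Thus an edge is reread at a rate proportional to how fast it moves, and all stored values stay accurate.

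\subsection{Overview of the Retry Rule}

Overestimating weights never makes a step unsafe, which is why old copies of edges may stay. They only weaken what we learn when no cut is found. Let $\vs^*$ be the value of $\vs$ at an optimum, and call $\sum_e w_e|s^*_e|$ the \emph{price} of the weights $w_e$. A failed search will show that
\[
(\text{optimality gap})+(\text{price of the current weights})\;\le\;3m+3^{-L}\cdot(\text{price of all weights on the stack}).
\]
The algorithm cannot compute prices, but it can replace the top batch by current weights. By the inequality, repeated failures then shrink the price of the top batch geometrically. After $O(\log m)$ failures the inequality holds without the top batch, at the loss of a factor $3$. After $L$ such rounds no batch is left, so the gap is $O(m)$. We then double $D$ and repeat.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Flows.} Let $\mB$ be the incidence matrix of a graph on $n$ vertices, so that $(\mB\vy)_e=y_v-y_u$ for $e=(u,v)$. A flow $\vf$ \emph{routes} the demand $\mB^\top\vf$. Given capacities $\vu$, a \emph{circulation} is a flow with $\mB^\top\vf=0$ and $0\le\vf\le\vu$. Its \emph{residual arcs} are each edge $e$ with $f_e<u_e$, at cost $c_e$, and the reverse of each edge $e$ with $f_e>0$, at cost $-c_e$.

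We use three textbook facts. For integer capacities the polytope of circulations has integral vertices. A circulation has minimum cost if and only if it has no residual cycle of negative cost. Finally, the difference $\vf'-\vf$ of two circulations is a nonnegative combination of simple cycles that agree with it in sign on every edge, with integer coefficients if $\vf'-\vf$ is integral. These cycles are residual for $\vf$, and their reverses are residual for $\vf'$.

\paragraph{Congestion approximators.} In an undirected graph with edge weights $w$, a flow has \emph{congestion} $\theta$ if it sends at most $\theta w_e$ over each edge $e$, in either direction.

\begin{theorem}[\cite{RST14,Pen16}; see \cite{LRW25} for a non-recursive construction]
\label{thm:rst}
Let $K$ be a connected undirected graph with $N$ vertices and weights $w$ in $[1,N^{O(1)}]$. In time $|E(K)|\log^{O(1)}N$ one can compute a laminar family $\mathcal{C}$ of vertex sets, with each vertex in $O(\log N)$ of them, such that the following holds with high probability in $N$. Every demand $\vg\perp\one$ with $|\vg(S)|\le w(\partial S)$ for all $S\in\mathcal{C}$ can be routed in $K$ with congestion $\log^{O(1)}N$.
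\end{theorem}

\begin{corollary}
\label{cor:tree}
There is $\alpha=\log^{O(1)}m$, $\alpha\ge1$, with the following property. Let $K$ be a connected multigraph with $\Ot(m)$ edges and weights between $m^{-O(1)}$ and $m^{O(1)}$. In time $\Ot(|E(K)|+k)$ one can compute a rooted tree $R$ of depth $O(\log m)$ whose leaves are the vertices of $K$. Give each edge of $R$ the weight of the cut that it induces in $K$. Then whp.\ every demand on the leaves that can be routed in $R$ with congestion $1$ can be routed in $K$ with congestion $\alpha$.
\end{corollary}

\begin{proof}
Attach $k$ pendant vertices to $K$, so that $N$ is polynomially related to $m$. Merge parallel edges, rescale the weights and apply Theorem~\ref{thm:rst}. Now remove the pendant vertices from the graph and from all sets. This does not increase any cut weight, and pendant edges carry no flow for a demand on $V(K)$, so the guarantee holds for $K$. Discard empty and repeated sets, add $V(K)$ and the singletons, and let $R$ be the inclusion tree.
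\end{proof}

\section{A Data Structure for Finding Cuts}
\label{sec:stack}

Fix a connected loopless graph $G=(V,E)$ with $m$ edges. A \emph{batch} is a set of pairs $(e,\omega)$, at most one for each $e\in E$, with weights $\omega$ between $m^{-O(1)}$ and $m^{O(1)}$. We keep a stack of at most $L$ batches, whose bottom batch contains every edge. Let $H$ be the undirected multigraph on $V$ that has one edge for each pair in each batch.

\begin{theorem}[Cut stack]
\label{thm:stack}
Let $\kappa>0$. A data structure, initialized in $O(m)$ time, maintains the stack and two vectors $\vy,\vg\in\R^V$ under the following operations.
\begin{itemize}
\item $\textsc{Push}(A)$ and $\textsc{Pop}()$ add or remove the top batch $A$, in time $\Ot(|A|+k)$.
\item An entry of $\vy$ can be read, and a number added to an entry of $\vg$, in time $\Ot(1)$.
\item $\textsc{Find}()$, called with a nonempty stack and $\vg\perp\one$, takes time $\Ot(1)$. It may fail, in which case $\vg$ can be routed in $H$ with congestion $\kappa\alpha^L$. Otherwise it selects a set $S\subseteq V$, and returns $\vg(S)$ and a number $\gamma>0$ with $|\vg(S)|>\kappa\gamma$.
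\item $\textsc{Shift}(\delta)$ adds $\delta\one_S$ to $\vy$, for the set $S$ just selected, in time $\Ot(1)$.
\item $\textsc{Sample}()$ returns a random pair of $H$ in time $\Ot(1)$. Each pair $(e,\omega)$ with $e\in\partial S$ is returned with probability at least $\omega/\gamma$. In particular these pairs have total weight at most $\gamma$.
\end{itemize}
The guarantee for a failed $\textsc{Find}$ holds whp.\ over any $m^{O(1)}$ adaptively chosen operations. The other guarantees always hold.
\end{theorem}

\begin{proof}
We keep a rooted tree $T$ whose nodes include $V$. Each tree edge $x$ has a weight $\gamma_x>0$, and $S_x$ denotes the vertices of $V$ below $x$. While the stack is empty, $T$ is the edgeless forest on $V$.

\paragraph{Construction.} Pushing an empty batch leaves $T$ unchanged. To push a nonempty batch $A$, let $X$ consist of the endpoints of its edges and all their ancestors in $T$. Let $K=T[X]+A$ be the connected weighted graph on $X$ formed by the tree edges inside $X$ and the pairs of $A$. Compute a tree $R$ for $K$ by Corollary~\ref{cor:tree}, with new nodes as its inner nodes. Replace the edges of $T[X]$ by $R$. Each node of $X$ keeps its children outside $X$, so the result $T'$ is a tree, rooted at the root of $R$. We save $T[X]$, and \textsc{Pop} puts it back.

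With each edge $x$ of $R$ we store the list of edges of $K$ that cross its cut, with prefix sums of their weights. These weights add up to $\gamma_x$. To \emph{sample from $x$}, pick an edge of this list with probability proportional to its weight. If it is a pair of $A$, return it. Otherwise it is an older tree edge, and we sample from that edge recursively.

Each push adds $O(\log m)$ to the depth, and $L$ is constant. So $T$ has depth $O(\log m)$, its weights stay polynomially bounded, and $K$ has $\Ot(|A|)$ edges. Each of them is on $O(\log m)$ lists. Hence a push takes time $\Ot(|A|+k)$ and a sample takes time $\Ot(1)$.

\paragraph{Correctness.} Whp.\ every tree $R$ has the property in Corollary~\ref{cor:tree}. That property concerns all demands at once, so adaptivity is harmless. We claim that with $j$ batches on the stack:
\begin{enumerate}
\item[(i)] A demand supported on $V$ that can be routed in $T$ with congestion $1$ can be routed in $H$ with congestion $\alpha^j$.
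\item[(ii)] Sampling from an edge $x$ of $T$ returns each pair $(e,\omega)$ of $H$ with $e\in\partial S_x$ with probability at least $\omega/\gamma_x$.
\end{enumerate}
Both are trivial for $j=0$. Assume them for $T$ and $H$, and push $A$.

For (i), take a flow of congestion $1$ in $T'$. Its part in $R$ routes a demand supported on $X$, so we may reroute that part in $K$. This gives a flow of congestion $\alpha$ in $T+A$. The edges of $A$ have their endpoints in $V$, so the part of the new flow in $T$ routes a demand supported on $V$. By induction it can be rerouted in $H$ with congestion $\alpha^{j+1}$.

For (ii), first let $x$ be an edge of $T'$ outside $R$. The subtree below $x$ is unchanged and contains no endpoint of $A$, so the claim is inherited. Now let $x$ be an edge of $R$, and let $e\in\partial S_x$. If $(e,\omega)$ belongs to $A$, it is on the list of $x$ and is picked with probability $\omega/\gamma_x$. Otherwise, consider the path in $T$ between the endpoints of $e$. Some edge $x'$ of this path has its ends on different sides of $x$ in $T'$. Edges of $T$ outside $T[X]$ are edges of $T'$ other than $x$, so $x'$ lies in $T[X]$ and is on the list of $x$. Since $e\in\partial S_{x'}$, the pair is returned with probability at least $(\gamma_{x'}/\gamma_x)(\omega/\gamma_{x'})=\omega/\gamma_x$.

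\textsc{Find} selects $S_x$ and $\gamma_x$ for any tree edge with $|\vg(S_x)|>\kappa\gamma_x$, and \textsc{Sample} samples from $x$. If there is no such edge, then $\vg$ is routed in $T$ with congestion $\kappa$, and (i) applies.

\paragraph{Maintaining the vectors.} Every node stores the sum of $\vg$ over its subtree. It also stores an offset, such that $y_v$ is the sum of the offsets from the root to $v$. We keep a list of the tree edges with $|\vg(S_x)|>\kappa\gamma_x$. Then \textsc{Shift} changes one offset, while reading $y_v$ or changing $g_v$ visits one root path.

\textsc{Push} and \textsc{Pop} exchange one top part of the tree, $T[X]$ or $R$, for the other. One pass over the old top part computes two numbers for each $v\in X$: the sum of offsets from the root to $v$, and the stored sum of $v$ minus those of its children in the top part. One pass over the new top part sets its offsets and sums so that these numbers are preserved, taking both to be zero at inner nodes of $R$, and updates the list. No other node is affected.
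\end{proof}

\section{Descent on Vertex Potentials}
\label{sec:descent}

For a connected loopless graph with $m$ edges, $\va,\vc\in\R^E$ and $\vb\in\R^V$, define
\begin{equation}
\label{eq:D}
\vs(\vy)=\mB\vy-\vc,\qquad D(\vy)=\sum_{e\in E}a_e|s_e(\vy)|-\vb^\top\vy,\qquad \gap(\vy)=D(\vy)-\min D.
\end{equation}

\begin{definition}
\label{def:tame}
The function $D$ is \emph{tame} if it attains its minimum and, for a given $M=m^{O(1)}$, we have $1/M\le a_e\le M$ for all $e$, $\gap(\mathbf{0})\le M$, and $\|\vs(\vy)\|_\infty\le M(1+\gap(\vy))$ for all $\vy$.
\end{definition}

\begin{theorem}
\label{thm:dual}
For tame $D$, whp.\ we can find $\vy$ with $\gap(\vy)\le1$ in time $\Ot(m^{1+1/L})$.
\end{theorem}

We prove this by halving the gap $O(\log m)$ times. Let $\Gamma=3^{L+1}m$. Until the last proof of this section, we are given $\vy^{(0)}$ with $\gap(\vy^{(0)})\le2\Gamma$, and we look for $\vy$ with $\gap(\vy)\le\Gamma$.

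\subsection{The Algorithm}

We descend on
\[
\Phi(\vy)=D(\vy)-\sum_{e}\ln\bigl(1+a_e|s_e(\vy)|\bigr).
\]
For $z\in\R$, define the weight and the flow of edge $e$ by
\[
w_e(z)=\frac{1}{a_e^{-1}+|z|},\qquad f_e(z)=\sign(z)\bigl(a_e-w_e(z)\bigr).
\]
Then $f_e$ is the derivative of $a_e|z|-\ln(1+a_e|z|)$, and $f_e'=w_e^2$. So $\Phi$ is differentiable, with gradient $\mB^\top\vf-\vb$, where $\vf$ has entries $f_e(s_e(\vy))$.

Write $s_e$ for the current value of $s_e(\vy)$. For each edge the algorithm stores an earlier value $\sbar_e$, together with $\wbar_e=w_e(\sbar_e)$ and $\fbar_e=f_e(\sbar_e)$. The cut stack holds $\vy$ and $\vg=\mB^\top\overline{\vf}-\vb$. We have $\vg\perp\one$, because $\vb\perp\one$ when $D$ is bounded below. To \emph{refresh} $e$ is to set $\sbar_e\gets s_e$ and update $\wbar_e$, $\fbar_e$ and two entries of $\vg$. This takes time $\Ot(1)$. The parameters are
\[
\kappa=(3\alpha)^{-L},\qquad \eps=\kappa/4,\qquad \eta=\eps/(r+1),
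\]
where $r=\Theta(\log m)$ is an integer with a sufficiently large constant factor.

\begin{algorithm2e}[ht]
\caption{Halving the gap}
\label{alg:descent}
\DontPrintSemicolon
\SetKwProg{Proc}{procedure}{}{}
\SetKwFor{Rep}{repeat}{}{}
\Proc{$\textsc{Halve}(\vy^{(0)})$}{
  Set $\vy\gets\vy^{(0)}$, refresh every edge, and start with an empty stack.\;
  Call $\textsc{Descend}(L)$ until it fails, then return $\vy$.\;
}
\Proc{$\textsc{Descend}(i)$}{
  \If{$i=0$}{
    Call $\textsc{Find}()$. If it fails, return \emph{failure}.\;
    $\textsc{Shift}(-\sign(\vg(S))\cdot\eta/\gamma)$.\label{line:shift}\;
    Refresh the edge returned by $\textsc{Sample}()$, and return \emph{success}.\label{line:sample}\;
  }
  \Rep{$k$ times}{
    \Rep{until $\textsc{Descend}(i-1)$ succeeds, at most $r$ times}{
      Let $F=E$ if $i=L$. Otherwise let $F$ be the edges refreshed since this call began.\;
      $\textsc{Push}(\{(e,\wbar_e):e\in F\})$;\quad $\textsc{Descend}(i-1)$;\quad $\textsc{Pop}()$.\;
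    }
    If all $r$ attempts failed, return \emph{failure}.\;
  }
  Return \emph{success}.\;
}
\end{algorithm2e}

The procedure is Algorithm~\ref{alg:descent}. A \emph{step} is one execution of Lines~\ref{line:shift} and~\ref{line:sample}. A failed call keeps the steps that it made. Induction on $i$ gives two facts.
\begin{enumerate}
\item[(F1)] A call to $\textsc{Descend}(i)$ makes at most $(kr)^i$ steps, and at least $k^i$ if it succeeds.
\item[(F2)] When $\textsc{Descend}(i)$ is entered with $i<L$, the graph $H$ contains $(e,\wbar_e)$ for every edge $e$.
\end{enumerate}
For (F2), note that the caller pushes either all edges, or all edges whose stored weight may have changed since the caller was entered.

\subsection{Progress per Step}

\begin{lemma}[Stored values are accurate]
\label{lem:accurate}
Whp., throughout the first $m^2$ steps and at every point of each shift, every edge $e$ satisfies
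\begin{equation}
\label{eq:accurate}
|f_e(s_e)-\fbar_e|\le2\eps\wbar_e,\qquad \wbar_e|s_e|\le2,\qquad \fbar_es_e\ge a_e|s_e|-2.
\end{equation}
\end{lemma}

\begin{proof}
Let $p_t$ be the probability that step $t$ refreshes $e$, given everything before its call to \textsc{Sample}. Put $p_t=0$ if there is no step $t$. Fix $t_0$. Let $Z_t=\exp(p_{t_0}+\dots+p_t)$ if none of the steps $t_0,\dots,t$ refreshes $e$, and $Z_t=0$ otherwise. Since $(1-p)\exp(p)\le1$, we have $\mathbb{E}Z_t\le1$, and so $\Pr[Z_t\ge\exp(r)]\le\exp(-r)$. Take a union bound over $e$ and $t_0\le t\le m^2$. Whp., the $p_t$ sum to at most $r$ over every run of steps that does not refresh $e$.

Step $t$ moves $s_e$ only if $e\in\partial S$, and then by $\eta/\gamma$. In that case $p_t\ge\wbar_e/\gamma$, by (F2) and Theorem~\ref{thm:stack}. So the step changes $\wbar_es_e$ by at most $\eta p_t$. Summing since the last refresh, and including the current step, gives
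\[
\wbar_e|s_e-\sbar_e|\le\eta(r+1)=\eps\le1/4.
\]
The function $1/w_e$ is $1$-Lipschitz, so $w_e\le\wbar_e/(1-\eps)$ between $\sbar_e$ and $s_e$. As $f_e'=w_e^2$, we get $|f_e(s_e)-\fbar_e|\le\eps\wbar_e/(1-\eps)^2\le2\eps\wbar_e$. Next, $w_e(z)|z|\le1$ for all $z$, so $\wbar_e|s_e|\le1+\eps$. Finally,
\[
\fbar_es_e\ge f_e(s_e)s_e-2\eps\wbar_e|s_e|\ge a_e|s_e|-1-2\eps(1+\eps)\ge a_e|s_e|-2.\qedhere
\]
\end{proof}

From now on we assume that the conclusions of Lemma~\ref{lem:accurate} and Theorem~\ref{thm:stack} hold.

\begin{lemma}[Few steps]
\label{lem:progress}
Algorithm~\ref{alg:descent} makes $\Ot(m)$ steps. At all times $\gap(\vy)=O(m\log m)$, and all $\wbar_e$ lie between $m^{-O(1)}$ and $M$.
\end{lemma}

\begin{proof}
Consider one of the first $m^2$ steps. By \eqref{eq:accurate} and (F2), at every point of the shift the derivative of $\Phi$ along $\one_S$ differs from $\vg(S)$ by at most $2\eps\sum_{e\in\partial S}\wbar_e\le2\eps\gamma=\kappa\gamma/2$. Since $|\vg(S)|>\kappa\gamma$, the step lowers $\Phi$ by at least $\eta\kappa/2$.

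After $t\le m^2$ steps we therefore have $\Phi(\vy)+t\eta\kappa/2\le\Phi(\vy^{(0)})\le D(\vy^{(0)})$. By tameness this gives
\[
\gap(\vy)+t\eta\kappa/2\;\le\;2\Gamma+m\ln\bigl(1+M^2(1+\gap(\vy))\bigr).
\]
Hence $\gap(\vy)=O(m\log m)$, and then $t=O(m\log m/(\eta\kappa))=\Ot(m)$. In particular step $m^2$ is never reached. By tameness all values of $|s_e|$ are at most $m^{O(1)}$, which bounds the weights.
\end{proof}

\subsection{What a Failure Certifies}

Fix a minimizer $\vy^*$ of $D$ and let $\vs^*=\vs(\vy^*)$. For the analysis only, define
\[
\Psi=\gap(\vy)+\sum_{e\in E}\wbar_e|s^*_e|,\qquad W(H)=\sum_{(e,\omega)\in H}\omega|s^*_e|.
\]
By tameness and Lemma~\ref{lem:progress}, $\Psi\le m^{O(1)}$ at all times. We take $r$ large enough that $\Psi\le3^r$.

\begin{lemma}[Failure]
\label{lem:fail}
Suppose that $\textsc{Descend}(i)$ is entered with graph $H$ and fails. Then, when it returns,
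\[
\Psi\le3^i\bigl(3m+3^{-L}W(H)\bigr).
\]
\end{lemma}

\begin{proof}
First let $i=0$, so that \textsc{Find} has failed. By \eqref{eq:accurate} and $|\fbar_e|=a_e-\wbar_e$,
\begin{align*}
\vg^\top(\vy-\vy^*)&=\sum_e\fbar_e(s_e-s_e^*)-\vb^\top(\vy-\vy^*)\\
&\ge\sum_e\bigl(a_e|s_e|-2\bigr)-\sum_e(a_e-\wbar_e)|s^*_e|-\vb^\top(\vy-\vy^*)=\Psi-2m.
\end{align*}
On the other hand, $\vg$ is routed in $H$ by a flow of congestion $\kappa\alpha^L=3^{-L}$. Pairing this flow with the potential differences of $\vy-\vy^*$ gives
\[
\vg^\top(\vy-\vy^*)\le3^{-L}\sum_{(e,\omega)\in H}\omega|s_e-s^*_e|\le3^{-L}\Bigl(W(H)+\sum_{(e,\omega)\in H}\omega|s_e|\Bigr).
\]
The last sum has at most $Lm$ terms. By \eqref{eq:accurate}, each was at most $2$ when its pair was pushed. A step increases the terms then on the stack by at most $\gamma\cdot\eta/\gamma\le1$ in total. By (F1), at most $(kr)^{L-1}\le m$ steps have been made since the bottom batch was pushed. So the sum is at most $(2L+1)m\le3^Lm$, and $\Psi\le3m+3^{-L}W(H)$.

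Now let $1\le i\le L$, and put $Q=3^{i-1}(3m+3^{-L}W(H))$. The call ends with $r$ failed attempts in a row. Let $\Psi_0$ be the value of $\Psi$ before the first of them, and $\Psi_j$ its value after the $j$-th. The batch pushed in attempt $j$ consists of current weights, so it adds at most $\Psi_{j-1}$ to $W(H)$. By induction,
\[
\Psi_j\le Q+3^{i-1-L}\,\Psi_{j-1}\le Q+\Psi_{j-1}/3.
\]
Therefore $\Psi_r\le\frac32Q+3^{-r}\Psi_0\le\frac32Q+1\le3Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
The last call to $\textsc{Descend}(L)$ fails and is entered with an empty stack. So by Lemma~\ref{lem:fail}, \textsc{Halve} returns $\vy$ with $\gap(\vy)\le\Psi\le3^{L+1}m=\Gamma$.

A call to $\textsc{Descend}(0)$ takes time $\Ot(1)$. For $i\ge1$, a call to $\textsc{Descend}(i)$ makes at most $kr$ attempts. Each pushes and pops at most $(kr)^i$ pairs, by (F1) if $i<L$, and because $m\le k^L$ if $i=L$. By induction the call takes time $\Ot(k^{i+1})$. Every successful call to $\textsc{Descend}(L)$ makes at least $k^L\ge m$ steps, so by Lemma~\ref{lem:progress} there are $\Ot(1)$ of them. Thus \textsc{Halve} takes time $\Ot(k^{L+1})=\Ot(m^{1+1/L})$.

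Finally, start from $\vy=\mathbf{0}$ and apply \textsc{Halve} to $\tau D$ for $\tau=1/M,2/M,4/M,\dots$, ending with the first $\tau\ge\Gamma$. Each $\tau D$ is tame, with a larger polynomial in place of $M$. The first call starts with gap at most $1$. Doubling $\tau$ turns a gap of at most $\Gamma$ into a gap of at most $2\Gamma$, as the next call requires. After these $O(\log m)$ calls, the gap for $D$ is at most $\Gamma/\tau\le1$.
\end{proof}

\begin{remark}
The descent needs no long numbers. One may round $\wbar_e$ up, and round $\fbar_e$ and the shift $\eta/\gamma$ toward zero, to multiples of $m^{-C}$ for a large constant $C$. The constants $2$ in \eqref{eq:accurate} leave room for these errors, there and in Lemma~\ref{lem:fail}, and a step still gains $\eta\kappa/4$.
\end{remark}

\section{Final Runtime Bound}
\label{sec:final}

It remains to turn approximate potentials into an exact flow, and to remove the assumption that all numbers are polynomially bounded. Call a circulation $\vf$ with potentials $\vy$ \emph{$\Delta$-optimal} for $\vc$ if every residual arc of $\vf$ has cost at least $-\Delta$ under the reduced costs $\vc-\mB\vy$. Reduced costs give each cycle the same cost as $\vc$. In the next two lemmas the graph is connected and loopless, and has integer capacities $1\le u_e\le m^{O(1)}$.

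\subsection{From Potentials to a Flow}

\begin{lemma}
\label{lem:small}
Suppose that the costs are multiples of $10n$ of magnitude $m^{O(1)}$, and that the minimum cost circulation $\vf^*$ is unique. Whp., in time $\Ot(m^{1+1/L})$, we can find $\vf^*$ and potentials $\vy$ such that $(\vf^*,\vy)$ is $4$-optimal.
\end{lemma}

\begin{proof}
Call $e$ \emph{free} if $0<f_e^*<u_e$. By uniqueness, $\vf^*$ is integral and the free edges form a forest. Let $I_e$ be $(-\infty,-10]$ if $f^*_e=0$, let it be $\{0\}$ if $e$ is free, and let it be $[10,\infty)$ if $f^*_e=u_e$. Write $\vt(\vy)=\mB\vy-\vc$.

We first show that some $\vy^\circ$ with entries of magnitude $m^{O(1)}$ has $t_e(\vy^\circ)\in I_e$ for all $e$. A simple residual cycle of $\vf^*$ either consists of the two arcs of one free edge, or has positive cost by uniqueness, and then cost at least $10n$. So no cycle becomes negative when we subtract $10$ from the cost of each residual arc of a non-free edge. Let $y^\circ_v$ be the least modified cost of a residual path, possibly empty, that ends at $v$. The triangle inequalities for $\vy^\circ$ say exactly that $t_e(\vy^\circ)\in I_e$.

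Now define
\[
\phi_e(t)=\frac{u_e}{2}\,t+\frac{u_e-1}{2}\,|t|+\frac{|t-10|+|t+10|}{4},\qquad D_0(\vy)=\sum_e\phi_e(t_e(\vy)).
\]
The function $\phi_e$ has slopes $0,\ \frac12,\ u_e-\frac12,\ u_e$ on the four intervals separated by $-10,0,10$. So $\phi_e(t)-f^*_et$ is constant on $I_e$, and grows at rate at least $\frac12$ away from $I_e$. Since $\vf^*$ is a circulation, $\sum_ef^*_et_e(\vy)$ does not depend on $\vy$. Hence $D_0(\vy)\ge D_0(\vy^\circ)+\frac12\sum_e\dist(t_e(\vy),I_e)$.

Choose $\delta=m^{-O(1)}$ small enough to guarantee $\delta\|\vt(\vy^\circ)\|_1\le1$, and let $D(\vy)=D_0(\vy)+\delta\|\vt(\vy)\|_1$. Up to an additive constant, $D$ has the form \eqref{eq:D} on the graph with three copies of each edge. It is piecewise linear and bounded below, so it attains its minimum, which lies between $D_0(\vy^\circ)$ and $D_0(\vy^\circ)+1$. Therefore
\[
\frac12\sum_e\dist(t_e(\vy),I_e)+\delta\|\vt(\vy)\|_1\le\gap(\vy)+1\qquad\text{for all }\vy.
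\]
This gives the last condition of Definition~\ref{def:tame}, and the others are immediate. Theorem~\ref{thm:dual} now yields $\vy$ with $\gap(\vy)\le1$, so every $t_e(\vy)$ is within $4$ of $I_e$. Thus $(\vf^*,\vy)$ is $4$-optimal. Moreover, comparing $t_e(\vy)$ with $\pm5$ tells us whether $e$ is empty, free or saturated. Conservation determines $\vf^*$ on the forest of free edges, and we compute it from the leaves inward.
\end{proof}

\subsection{Scaling and Proof of Main Theorem}

\begin{lemma}[Cost scaling]
\label{lem:cost}
Let the costs be integers of magnitude at most $C$. An integral minimum cost circulation can be found in $O(\log(mC))$ rounds. A round consists of trials that are repeated until one succeeds. Each trial takes time $\Ot(m^{1+1/L})$ and succeeds with probability at least $1/3$.
\end{lemma}

\begin{proof}
The zero circulation with zero potentials is $C$-optimal. Once an integral circulation is $\Delta$-optimal with $\Delta<1/n$, every simple residual cycle has integer cost greater than $-1$, so the circulation is optimal. It therefore suffices to halve $\Delta$ in each round. Rescale costs and potentials so that the current pair $(\vf,\vpi)$ is $1$-optimal.

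Let $\widehat{\vc}$ be the reduced costs $\vc-\mB\vpi$, clipped to $[-2n,2n]$. Put $q=4\sum_eu_e$. Independently for each edge, let $c'_e$ be a uniformly random multiple of $1/q$ within $1/4$ of $\widehat c_e$. There are at least $q/2$ choices. With the other costs fixed, the optimal value is a concave piecewise linear function of $c'_e$ with integer slopes in $[0,u_e]$, so it has at most $u_e$ breakpoints. Two optimal circulations can differ on $e$ only if $c'_e$ is a breakpoint. Hence the optimum $\vf'$ for $\vc'$ is unique with probability at least $1-\sum_e2u_e/q=1/2$.

In that case, apply Lemma~\ref{lem:small} to $10nq\,\vc'$ and divide the potentials by $10nq$. Whp.\ this gives $(\vf',\vy)$ that is $\frac14$-optimal for $\vc'$, and hence $\frac12$-optimal for $\widehat{\vc}$.

We claim that $\vf'=\vf$ on every clipped edge. Under $\vc'$, every residual arc of $\vf$ costs at least $-5/4$. By $1$-optimality, a clipped edge has just one residual arc, the one of positive cost, and it costs at least $2n-1/4$. So a simple residual cycle through a clipped edge has positive cost. But every cycle in the decomposition of $\vf'-\vf$ has cost at most zero, because $\vf'$ is optimal. This proves the claim.

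Thus, on the residual arcs of $\vf'$, clipping has only lowered costs. It follows that $(\vf',\vpi+\vy)$ is $\frac12$-optimal for $\vc$. A trial runs this procedure, stops it if it exceeds its time bound, and checks in linear time that the output is an integral $\frac12$-optimal circulation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Saturate the loops of negative cost, and remove all loops and isolated vertices. Then $n\le2m$, and $|d_v|\le mU$ by feasibility.

\paragraph{Removing the demands.} Add a vertex $\rho$. If $d_v>0$, add an edge $(v,\rho)$ of capacity $d_v$, and if $d_v<0$, add an edge $(\rho,v)$ of capacity $-d_v$. Give the new edges cost $-nU$. Flows routing $\vd$ correspond to circulations that saturate all new edges. Every optimal circulation does so. Otherwise its difference from a saturating circulation contains a simple residual cycle through $\rho$, of cost at most $-2nU+(n-1)U<0$. So it suffices to find a minimum cost circulation. We reuse $m$ for the number of edges, and note that capacities and costs are now $O(mU)$.

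\paragraph{Capacity scaling.} For capacities $\vu\ne\mathbf{0}$, recursively find an integral optimum $\vf$ for $\lfloor\vu/2\rfloor$. Then $2\vf$ is optimal for $2\lfloor\vu/2\rfloor$. We claim that some optimum for $\vu$ differs from $2\vf$ by at most $m$ on each edge. Take an integral optimum $\vf^*$ and decompose $\vf^*-2\vf$ into unit cycles. Those that are residual for $2\vf$ under the capacities $2\lfloor\vu/2\rfloor$ have nonnegative cost, and we drop them. Each remaining cycle traverses, in the forward direction, an edge with $2f_e=2\lfloor u_e/2\rfloor$. On such an edge $f^*_e-2f_e\le1$, so it lies on only one cycle. Hence at most $m$ cycles remain, which proves the claim.

So it suffices to add to $2\vf$ a minimum cost circulation in its residual graph, with the residual capacities capped at $m$. To make this graph connected and of size $\Theta(m)$, add a vertex with $\Theta(m)$ outgoing edges of capacity $1$ and cost $0$, at least one to every other vertex. No circulation uses these edges. Now Lemma~\ref{lem:cost} applies.

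\paragraph{Runtime.} There are $O(\log(mU))$ levels of capacity scaling, each with $O(\log(mU))$ rounds of cost scaling. Every trial succeeds with probability at least $1/3$, regardless of the past. By a Chernoff bound, whp.\ there are $O(\log^2(mU))$ trials in total. The total time is $\Ot(m^{1+1/L}\log^2U)$.
\end{proof}

For maxflow from $s$ to $t$, give all edges cost $0$ and add an edge $(t,s)$ of cost $-1$ and capacity $mU$. Lemma~\ref{lem:cost} then needs only $O(\log m)$ rounds, and the time is $\Ot(m^{1+1/L}\log U)$. This also recovers the maxflow bound of \cite{BGJ22}.

\end{document}
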